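\documentclass[10pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumerate}

\newcommand{\F}{\mathbb F}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\Gm}{\mathbb G_{\mathrm m}}
\newcommand{\cP}{\mathcal P}
\newcommand{\cX}{\mathcal X}
\DeclareMathOperator{\ex}{ex}
\DeclareMathOperator{\NG}{NG}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\dlog}{dlog}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\vol}{vol}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{conjecture}{Conjecture}

\title{Cross-ratios and the Tur\'an number of $K_{4,5}$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that $\ex(n,K_{4,5})/n^{5/3}$ tends to infinity. The best previous lower bounds for the Tur\'an numbers of $K_{4,5}$ and $K_{4,6}$ had the order of magnitude of Brown's $K_{3,3}$-free construction from 1966, and it was open whether either number is of larger order. Our graphs are variants of the projective norm graphs over prime fields, in which the norm is replaced by a bounded number of rounded multiplicative characters. We show in general that a lower bound on the multiplicative rank of the cross-ratios in algebraic families of $t+s$ points on the projective line yields a lower bound on $\ex(n,K_{t,s})$, and we determine the optimal such rank bound for $t=4$, $s=5$.
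\end{abstract}

\section{Introduction and results}

\subsection{Projective norm graphs and Brown's bound}

The Tur\'an number $\ex(n,H)$ is the maximum number of edges in an $H$-free graph on $n$ vertices. K\H{o}v\'ari, S\'os and Tur\'an~\cite{KST} proved that $\ex(n,K_{t,s})=O(n^{2-1/t})$ for $t\le s$. This is the correct order for $t=2$ (Klein~\cite{E}) and $t=3$ (Brown~\cite{Br}), and whenever $s$ is large enough in terms of $t$. Alon, R\'onyai and Szab\'o~\cite{ARSz}, building on~\cite{KRSz}, showed that $s>(t-1)!$ suffices, and Bukh~\cite{Bukh} lowered this to an exponential function of $t$. The construction of~\cite{ARSz} is the \emph{projective norm graph} $\NG(q,t)$. Its vertex set is $\F_{q^{t-1}}\times\F_q^*$, and $(x,a)$ is joined to $(y,b)$ if the norm of $x+y$ equals $ab$.

For $t=4$ this leaves $K_{4,4}$, $K_{4,5}$ and $K_{4,6}$. The graph $\NG(q,4)$ avoids $K_{4,7}$ and, by a theorem of Ball and Pepe~\cite{BP}, also $K_{5,5}$. It does not help with the three remaining cases: by the work of Grosu~\cite{G}, of Bayer, M\'esz\'aros, R\'onyai and Szab\'o~\cite{BMRSz}, and of M\'esz\'aros, R\'onyai and Szab\'o~\cite{MRSz}, it contains $K_{4,6}$ for all $q\ge5$. This led the authors of~\cite{MRSz} to conjecture that $\ex(n,K_{4,6})=o(n^{7/4})$.

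Random graphs do not help either. The deletion method~\cite{ESp} gives
\begin{equation}\label{eq:deletion}
\ex(n,K_{t,s})=\Omega\big(n^{2-\frac{s+t-2}{st-1}}\big),
\end{equation}
and even for $K_{4,6}$ this exponent is smaller than $5/3$. So the best known lower bound for all three graphs has been the bound $\Omega(n^{5/3})$ that they inherit from $K_{3,3}$. As is pointed out in~\cite{BMRSz}, it was not known whether even $\ex(n,K_{4,6})$ is of larger order than $n^{5/3}$.

\subsection{Grids and cross-ratios}

A \emph{$t\times s$ grid} over a field is a tuple $(x_1,\dots,x_t;y_1,\dots,y_s)$ of $t+s$ distinct points of the projective line. Its \emph{mixed cross-ratios} are the elements
\[
[x_i,x_{i'};y_j,y_{j'}]=\frac{(x_i-y_j)(x_{i'}-y_{j'})}{(x_i-y_{j'})(x_{i'}-y_j)} .
\]
They are monomials in the $N=(t-1)(s-1)$ elements $z_{ij}=[x_1,x_i;y_1,y_j]$ with $i,j\ge2$. Let $Z_{t,s}\subseteq\Gm^N$ be the set of vectors $(z_{ij})$ that arise from grids. Put $z_{1j}=z_{i1}=1$. Then $Z_{t,s}$ is defined by requiring that all $3\times3$ minors of the matrix $(z_{ij})$ vanish and that none of its $2\times2$ minors does. Its dimension is $t+s-3$.

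A copy of $K_{t,s}$ in a projective norm graph gives a grid whose mixed cross-ratios all have norm $1$. We shall work over a prime field $\F_p$ and replace the norm by characters $\F_p^*\to\R/\Z$, rounded to values in a finite group $A$. For random characters, one expects each multiplicatively independent cross-ratio to be small with probability about $1/|A|$. So a family of grids with $d$ parameters and $\rho$ independent cross-ratios should contribute about $p^d|A|^{-\rho}$ bad grids. The gain over~\eqref{eq:deletion} comes from counting grids only up to M\"obius transformations. Counting forbidden subgraphs in clusters is also the idea behind the work of Conlon, Pohoata and Zakharov~\cite{CPZ} on the box problem.

This suggests the following definitions. A \emph{variety} is a locally closed subset of a torus $\Gm^\ell$, over $\C$ unless stated otherwise. For an irreducible variety $W$ let $T(W)$ be the smallest subtorus that has a coset containing $W$, and put $\rk W=\dim T(W)$. Equivalently, $\rk W$ is the rank of the group generated by the coordinate functions in $\C(W)^*/\C^*$. A variety $Y$ is \emph{$\kappa$-semistable} if
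\[
\rk W\ge\kappa\dim W\qquad\text{for every irreducible variety }W\subseteq Y.
\]

\subsection{Results}

\paragraph{Tur\'an numbers.}
Our main result answers the question from~\cite{BMRSz} for $K_{4,6}$, and does so already for $K_{4,5}$.

\begin{thm}\label{thm:main}
We have
\[
\lim_{n\to\infty}\frac{\ex(n,K_{4,5})}{n^{5/3}}=\infty .
\]
In particular, the same holds for $K_{4,6}$.
\end{thm}

The theorem does not improve the exponent $5/3$, and it does not cover $K_{4,4}$. We explain both limitations in Section~\ref{sec:remarks}. It is a special case of a general principle.

\begin{thm}\label{thm:transfer}
Let $t,s\ge3$ and let $\kappa>1$ be rational. If $Z_{t,s}$ is $\kappa$-semistable, then
\[
\lim_{n\to\infty}\frac{\ex(n,K_{t,s})}{n^{2-\frac1{\kappa+1}}}=\infty .
\]
\end{thm}

A first moment computation reaches the exponent in Theorem~\ref{thm:transfer}, but only with a bounded constant in front. The unbounded factor comes from one last character, which is not chosen at random. Its existence rests on a covering lemma for tori (Lemma~\ref{lem:cover}).

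\paragraph{Ranks of grids.}
Theorem~\ref{thm:main} follows from Theorem~\ref{thm:transfer} and the next result.

\begin{thm}\label{thm:rank}
The variety $Z_{4,5}$ is $2$-semistable.
\end{thm}

Since $Z_{4,5}$ has dimension $6$ and lies in $\Gm^{12}$, the constant $2$ cannot be increased.

\section{Proofs}

\subsection{Ranks of grids}

In this subsection $k\subseteq K$ are algebraically closed fields of characteristic $0$. Elements of $\PP^1(k)$ are called \emph{constant}. For a grid over $K$ let $\Gamma$ be the group generated by $k^*$ and the mixed cross-ratios. The \emph{rank} $\rho$ of the grid over $k$ is the rank of $\Gamma/k^*$, and its \emph{dimension} $d$ is the transcendence degree of $k(\Gamma)$ over $k$. Clearly $\rho\ge d$. By passing to the generic point of $W$, Theorem~\ref{thm:rank} becomes the statement that $\rho\ge2d$ for every $4\times5$ grid.

M\"obius transformations do not change $\Gamma$. If three of the points are constant, then the points generate the field $k(\Gamma)$. We also note that if $k\subseteq k'\subseteq K$ is algebraically closed and contains the mixed cross-ratios of a subgrid, then
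\begin{equation}\label{eq:add}
\rho\ \ge\ (\text{rank of the subgrid over }k)+(\text{rank of the grid over }k').
\end{equation}

Let $S\subseteq\PP^1(k)$ be finite with $|S|\ge3$, and let $y\in K\setminus k$. We write $\Gamma_S(y)$ for the group of rational functions of $y$ whose zeros and poles lie in $S$. Its rank modulo $k^*$ is $|S|-1$, and these ranks add up for algebraically independent elements $y$. The $k$-span $\Omega_S(y)$ of $\dlog\Gamma_S(y)$ consists of the differentials of $k(y)$ that have at most simple poles, all of them in $S$. Its dimension is $|S|-1$.

\begin{lemma}\label{lem:mobius}
If $\Gamma_S(y)\Gamma_S(y')$ has rank $|S|-1$ modulo $k^*$, then $y'=g(y)$ for a M\"obius transformation $g$ that permutes $S$.
\end{lemma}

\begin{proof}
The assumption gives $\Omega_S(y)=\Omega_S(y')$. The ratios of the nonzero elements of $\Omega_S(y)$ generate $k(y)$. Hence $k(y)=k(y')$, that is, $y'=g(y)$. Comparing poles shows that $g$ permutes $S$.
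\end{proof}

\begin{lemma}\label{lem:nocoset}
A $t\times s$ grid with $t,s\ge3$ and $d\ge1$ has $\rho\ge d+1$.
\end{lemma}

\begin{proof}
If $\rho=d$, then the locus of $(z_{ij})$ over $k$ is dense in a coset of a subtorus. Take a one-dimensional coset inside it through a point of $Z_{t,s}$. This gives a matrix $(c_{ij}u^{m_{ij}})$ of rank $2$ over $k(u)$ with no vanishing entry or $2\times2$ minor. Here $m_{1j}=m_{i1}=0$, and some $m_{ij}$ is nonzero. Expand the determinant of a $3\times3$ submatrix containing the positions $(1,1)$ and $(i,j)$, and group the six terms by their degree in $u$. There are at least two groups, and each sums to zero.

The sum of an even and an odd term is, up to sign, an entry times a $2\times2$ minor. So no group consists of one even and one odd term. This rules out three groups of size two, and so there are exactly two groups. The three even terms have the same total degree as the three odd terms. Hence each of the two groups contains equally many even and odd terms. But then one group consists of one even and one odd term, a contradiction.
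\end{proof}

\begin{lemma}\label{lem:curve}
A $4\times5$ grid of dimension $1$ in which $x_1,x_2,y_1,y_2,y_3$ are constant has $\rho\ge3$.
\end{lemma}

\begin{proof}
Suppose that $\rho\le2$. Normalize $x_1=0$, $x_2=\infty$, and put $S=\{y_1,y_2,y_3\}$. If all the $x_i$ were constant, then a nonconstant $y_j$ would give $\rho\ge3$. So we may assume that $x=x_3$ is nonconstant. Then $\Gamma_S(x)$ has finite index in $\Gamma$. The point $y=y_4$ is nonconstant, as otherwise $\Gamma$ would contain $\Gamma_{S\cup\{y\}}(x)$, which has rank $3$. By Lemma~\ref{lem:mobius}, the point $x'=x_4$ is either constant or equal to $g(x)$, where $g$ is not the identity and permutes $S$. In the latter case $g$ has finite order.

Consider the smooth projective curve with function field $k(x,y)$, and the fibres of the map $x$ from it to $\PP^1$, viewed as divisors. The functions
\[
y,\qquad \frac{x-y}{x-y_1},\qquad \frac{x'-y}{x'-y_1}
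\]
lie in $\Gamma$, so their divisors are rational combinations of the three fibres over $S$. Consequently the divisors of $y$, $y-x$ and $y-x'$ are rational combinations of fibres, and their zeros lie over $S$.

The function $y$ vanishes over one point of $S$ and has poles over another. Let $c$ be the third point. Both $x$ and $x'$ are finite and nonzero over $S$, so $y-x$ and $y-x'$ have poles wherever $y$ does, and they can vanish only over $c$. In addition, the fibre over $\infty$ has coefficient $-1$ in the divisor of $y-x$. The divisor has degree zero, so the fibre over $c$ has coefficient greater than $1$. In particular $y=c$ on this fibre.

If $x'$ is constant, then the vanishing of $y-x'$ over $c$ gives $x'=c$, which is impossible in a grid. If $x'=g(x)$, then the fibre over $g^{-1}(\infty)$ has coefficient $-1$ in the divisor of $y-x'$, so again the fibre over $c$ has coefficient greater than $1$. Subtracting, we find that $c$ is a double fixed point of $g$. In characteristic $0$, a nontrivial M\"obius transformation of finite order has no such point.
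\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:rank}]
We show that $\rho\ge2d$. This is trivial for $d=0$, and for $d=1$ it is Lemma~\ref{lem:nocoset}.

\medskip\noindent
\emph{The case $d=2$.} By Lemma~\ref{lem:nocoset} we only have to exclude $\rho=3$. Take algebraically independent $u_1,u_2\in\Gamma$, and a real-valued valuation $\nu$ of $k(\Gamma)$, trivial on $k$, with $\nu(u_1)=1$ and $\nu(u_2)=\sqrt2$. Its values span a $2$-dimensional space over $\Q$. So if $\rho=3$, then the kernel of $\nu$ on $\Gamma/k^*$ has rank $1$. Let $k'$ be the algebraic closure of the field generated by $k$ and this kernel. Over $k'$ the grid has dimension $1$ and rank at most $2$.

For any $\lambda\ne0,1$, one of $\lambda$, $1-\lambda$ and $\lambda/(\lambda-1)$ has valuation $0$. So after relabelling and normalizing we may assume that $(x_1,x_2,x_3,x_4)=(0,\infty,1,\lambda)$ with $\nu(\lambda)=0$. Each $y_j$ satisfies
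\[
\nu(y_j)=0\qquad\text{or}\qquad\nu\Big(\frac{y_j-1}{y_j-\lambda}\Big)=0,
\]
and three of the five points satisfy the same alternative. Together with $x_1,x_2$, or with $x_3,x_4$, they form a $2\times3$ subgrid whose mixed cross-ratios lie in $k'$. A M\"obius transformation moves this subgrid into $\PP^1(k')$, contradicting Lemma~\ref{lem:curve} over $k'$.

\medskip\noindent
\emph{The case $d\ge3$.} Let $x_1,x_2,x_3$ be constant, let $S=\{x_1,\dots,x_4\}$, and let $k'$ be the algebraic closure of $k(x_4)$. Let $e$ be the transcendence degree of the $y_j$ over $k'$, so that $d\in\{e,e+1\}$ and $e\ge2$. If some $y_j$ lies in $\PP^1(k')$, then $\rho\ge3e\ge2e+2$ and we are done. So assume that all the $y_j$ are transcendental over $k'$. Over the algebraic closure $k''$ of $k'(y_j)$, for any $j$, the grid has rank at least $3(e-1)$. This settles the case $d=e$. It remains to prove that $\rho\ge2e+2$ when $x_4$ is nonconstant.

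Call $y_i$ and $y_j$ \emph{parallel} if they are algebraically dependent over $k'$. Suppose first that the largest parallel class has size $c\ge2$, and define $k''$ using a member of this class. Together with $S$, the class forms a subgrid of dimension $2$ over $k$. Its rank is at least $2$, and at least $3$ if $c\ge3$, by Lemma~\ref{lem:nocoset}. So~\eqref{eq:add} gives $\rho\ge3e-1$, and $\rho\ge3e$ if $c\ge3$. This suffices unless $e=c=2$ and the rank over $k''$ is exactly $3$. In that case, by Lemma~\ref{lem:mobius}, the other three points $y_j$ are related by M\"obius transformations permuting $S$. These transformations are defined over $k'$, so the three points are parallel, contradicting $c=2$.

Finally suppose that no two of the $y_j$ are parallel. We use the classical argument that bounds the rank of a web~\cite{Bol}. Working over $k'$, we estimate the dimension of the space of relations $\omega_1+\dots+\omega_5=0$ with $\omega_j\in\Omega_S(y_j)$. Choose a general smooth point of a variety with function field $k'(y_1,\dots,y_5)$. The differentials $l_j$ of the $y_j$ at this point are pairwise non-proportional and span the $e$-dimensional cotangent space. A relation integrates to an identity $F_1+\dots+F_5=0$ in the completed local ring. Here $F_j$ is a power series without constant term in $y_j$ minus its value at the point. If $a$ is the smallest degree occurring in the $F_j$, then the terms of degree $a$ form a linear relation among $l_1^a,\dots,l_5^a$.

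The Hilbert function of five distinct points of a projective space increases strictly until it reaches $5$. Hence $l_1^a,\dots,l_5^a$ span a space of dimension at least $\min(5,e+a-1)$. Filtering the relations by $a$, we see that they form a space of dimension at most $(5-e)+(4-e)+\dots+1=\binom{6-e}2$. The space $\sum_j\Omega_S(y_j)$ is spanned by $\Omega_S(y_1)$ and $\dlog\Gamma$, and so
\[
\rho\ \ge\ 15-\binom{6-e}{2}-3 .
\]
For $e=2,3,4,5$ the right hand side is $6,9,11,12$, which is at least $2e+2$.
\end{proof}

We record one more property of grids. It is the complex counterpart of the $K_{3,3}$-freeness of $\NG(q,3)$.

\begin{lemma}\label{lem:torsion}
For $t,s\ge3$ the variety $Z_{t,s}$ contains no torsion point of $\Gm^N$.
\end{lemma}

\begin{proof}
Suppose that a grid in $\C$ has $|z_{ij}|=1$ for all $i,j$. Then $|y_j-x_1|/|y_j-x_i|$ does not depend on $j$. So the circle or line through $y_1,y_2,y_3$ is an Apollonius circle of the pair $x_1,x_i$, and the inversion in it sends $x_1$ to $x_i$. This holds for $i=2$ and $i=3$, so $x_2=x_3$, a contradiction.
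\end{proof}

\subsection{Stable varieties}

From now on we fix a rational number $\kappa>1$, and semistable means $\kappa$-semistable. The aim of this subsection is to replace $Z_{t,s}$ by varieties whose points are, in a suitable sense, pairwise independent. We need two facts about subvarieties of tori. The first follows from the theorem of Evertse, Schlickewei and Schmidt on unit equations, as we show in the Appendix.

\begin{lemma}\label{lem:ess}
For every semistable variety $Y\subseteq\Gm^\ell$ there is a function $f$ such that $|Y\cap\Gamma^\ell|\le f(R)$ for every subgroup $\Gamma\subseteq\C^*$ of rank at most $R$. In particular, $Y$ contains only finitely many torsion points.
\end{lemma}

The second is a finiteness theorem that goes back to Poizat~\cite{Po}; see also~\cite{BMZ}, and~\cite{HP,BD} for the formulation used here.

\begin{thm}\label{thm:finite}
Let $V\subseteq\Gm^\ell$ be closed and irreducible. Call a closed irreducible $W\subseteq V$ geodesic-optimal if $\rk W'-\dim W'>\rk W-\dim W$ for every closed irreducible $W'$ with $W\subsetneq W'\subseteq V$. Then only finitely many subtori occur as $T(W)$ for a geodesic-optimal $W$.
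\end{thm}

Call an irreducible variety $W$ \emph{tight} if $\rk W=\kappa\dim W>0$. Suppose that $W$ is tight and lies in an irreducible semistable variety $Y$. Every larger closed irreducible $W'\subseteq\overline Y$ meets $Y$ in a dense open set, so it satisfies $\rk W'-\dim W'\ge(\kappa-1)\dim W'$. Thus $\overline W$ is geodesic-optimal in $\overline Y$. Hence \emph{the tight subvarieties of $Y$ give rise to only finitely many tori $T(W)$}.

An irreducible variety $X\subseteq\Gm^\ell$ defined over $\overline\Q$, with $\ell\ge1$, is called \emph{stable} if
\begin{itemize}
\item it is semistable and contains no torsion point,
\item it has no tight subvariety of dimension smaller than $\dim X$, and
\item it is a single point, or $\rk X=\ell$.
\end{itemize}

\begin{prop}\label{prop:strat}
Let $Z\subseteq\Gm^N$ be a semistable variety over $\overline\Q$ without torsion points. Then there are finitely many stable varieties $X_i\subseteq\Gm^{\ell_i}$, with $\ell_i\le N$, and monomial maps $\pi_i:\Gm^N\to\Gm^{\ell_i}$, such that $Z\subseteq\bigcup_i\pi_i^{-1}(X_i)$.
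\end{prop}

\begin{proof}
Algebraic points of $Z$ are stable. By Noetherian induction it is therefore enough to prove the following. If $Y\subseteq\Gm^\ell$ is irreducible, semistable, defined over $\overline\Q$ and of positive dimension, then a monomial map to a torus of dimension at most $\ell$ sends a dense open subset of $Y$ into a stable variety.

We use induction on $\dim Y$. After applying a monomial map that restricts to an isomorphism on $T(Y)$, we may assume that $\rk Y=\ell$. Let $\Sigma$ be the union of the tight subvarieties of $Y$ of dimension smaller than $\dim Y$. Its closure is invariant under the automorphisms of $\C$ over $\overline\Q$, so it is defined over $\overline\Q$. If $\Sigma$ is not dense, then removing $\overline\Sigma$ and the finitely many torsion points leaves a stable variety.

If $\Sigma$ is dense, then there are an integer $a$ with $0<a<\dim Y$ and a subtorus $T$ of dimension $\kappa a$ such that the tight subvarieties with $T(W)=T$ are dense in $Y$. Let $\pi$ be the quotient map by $T$, written as a monomial map. By semistability every fibre of $\pi|_Y$ has dimension at most $a$. A dense set of points lies on fibres of dimension $a$, so all nonempty fibres have dimension exactly $a$. Let $Y'\subseteq\pi(Y)$ be a dense open subset of $\overline{\pi(Y)}$, defined over $\overline\Q$. Then $0<\dim Y'<\dim Y$.

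For an irreducible $W'\subseteq Y'$, the preimage of $W'$ in $Y$ has a component of dimension $\dim W'+a$. The rank of this component is at most $\rk W'+\kappa a$. The semistability of $Y$ gives $\rk W'\ge\kappa\dim W'$. So $Y'$ is semistable, and we apply the induction hypothesis to it.
\end{proof}

Call a constructible set $Y\subseteq\Gm^\ell$ \emph{thin} if
\[
\kappa\dim(Y\cap H)<\dim H\qquad\text{for every algebraic subgroup }H\ne\Gm^\ell,
\]
where $\dim\emptyset=-\infty$. Given positive integers $h\le B$ and tuples $w,w'$, we write $w\prec w'$ if every $w_i^h$ is a monomial in the coordinates of $w'$ with exponents of absolute value at most $B$.

\begin{prop}\label{prop:thin}
Let $X\subseteq\Gm^\ell$ and $X'\subseteq\Gm^{\ell'}$ be stable.
\begin{enumerate}[(i)]
\item The variety $X$ is thin.
\item For suitable $h$ and $B$, the set $\{(w,w')\in X\times X':w\not\prec w'\}$ is thin.
\end{enumerate}
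\end{prop}

\begin{proof}
(i) Let $W$ be a component of $X\cap H$. If $W$ is a point, then it is not torsion, so $\dim H>0$. Otherwise $\dim W<\dim X$, because $\rk X=\ell$. Hence $\dim H\ge\rk W>\kappa\dim W$.

\medskip\noindent
(ii) Let $V\subseteq X\times X'$ be irreducible. Let $V_1$ be the closure of its projection in $X$, and let $F\subseteq X'$ be a component of a general fibre of this projection. The torus $T(V)$ projects onto $T(V_1)$, and the kernel contains $T(F)$. Therefore
\begin{equation}\label{eq:product}
\rk V\ge\rk V_1+\rk F\ge\kappa\dim V_1+\kappa\dim F=\kappa\dim V ,
\end{equation}
and so $X\times X'$ is semistable.

Now let $H$ be a proper algebraic subgroup, and let $V$ be a component of $(X\times X')\cap H$ with $\kappa\dim V\ge\dim H$. Then equality holds throughout~\eqref{eq:product}, and $T=T(V)$ is the identity component of $H$. Thus $V$ lies in a torsion coset of $T$. If $V_1$ were a point, it would be a torsion point. So $V_1$ is tight, which forces $V_1=X$ and $\ell=\kappa\dim X$. By symmetry $V$ also dominates $X'$, and $\ell'=\kappa\dim X'$. The variety $F$ is a point or is dense in $X'$, and the latter would give $\dim H=\ell+\ell'$. Hence, again using symmetry, $\dim V=\dim X=\dim X'$ and $\dim T=\ell=\ell'$. The two projections $\alpha,\beta:T\to\Gm^\ell$ are surjective, so they are isogenies.

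We claim that there are only finitely many such $V$, as $H$ varies. Since $V$ is tight, there are finitely many possibilities for $T$. Write $\overline V=(1,c)\cdot U$ with $U\subseteq T$. Then $U$ is a component of $\alpha^{-1}(\overline X)$, so there are finitely many possibilities for $U$. Moreover $c\cdot\beta(U)=\overline{X'}$, so $U$ determines $c$ up to the stabilizer of $\overline{X'}$. This stabilizer is finite, as otherwise $X'$ would have a subvariety $W$ with $\rk W=\dim W>0$. The claim follows.

On a torsion coset of $T$, some power of each $w_i$ equals a fixed monomial in $w'$, because $\beta$ is an isogeny. So there are $h$ and $B$ such that $w\prec w'$ holds on all the varieties $V$. Removing the pairs with $w\prec w'$ therefore leaves a thin set.
\end{proof}

\subsection{Random characters}

A \emph{character} is a homomorphism $\chi:\F_p^*\to\R/\Z$. We write $\|\cdot\|$ for the distance from $0$ in $\R/\Z$, and $\|\chi(w)\|=\max_i\|\chi(w_i)\|$ for a tuple $w$. For each constructible set $Y$ defined over $\Q$ we fix a description by polynomial equations and inequations with integer coefficients, and use it to define $Y(\F_p)$. We need the following uniform statement about reduction modulo $p$, which is proved in the Appendix.

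\begin{lemma}\label{lem:reduction}
Let $Y\subseteq\Gm^\ell$ be constructible and defined over $\Q$. There is a constant $c$ such that for every $L\ge2$, all but at most $L^c$ primes $p$ have the following property. If $H$ is defined by at most $\ell$ equations $w^a=1$ with $a\in\Z^\ell\cap[-L,L]^\ell$, then
\[
|(Y\cap H)(\F_p)|\le L^c\,p^{\dim(Y\cap H)} .
\]
Here the dimension is taken over $\C$, and $p^{-\infty}=0$.
\end{lemma}

Fix a positive integer $r$ and a real number $0<\gamma<1$, and put
\begin{equation}\label{eq:m}
m=\big\lfloor(\gamma p^{1/\kappa})^{1/r}\big\rfloor .
\end{equation}
Let $\chi_1,\dots,\chi_r$ be independent, uniformly random characters. A tuple $w\in(\F_p^*)^\ell$ \emph{survives} if $\|\chi_j(w)\|\le1/m$ for $j=1,\dots,r$. A \emph{short relation} of $w$ is a nonzero vector $a\in\Z^\ell\cap[-m,m]^\ell$ with $w^a=1$.

\begin{prop}\label{prop:random}
Let $p$ be large.
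\begin{enumerate}[(i)]
\item If the short relations of $w$ span a space of dimension $\ell-\rho$, then $w$ survives with probability at most $C^rm^{-\rho r}$, where $C$ depends only on $\ell$.
\item Let $Y\subseteq\Gm^\ell$ be thin and defined over $\Q$, and let $r$ be large enough in terms of $Y$ and $\kappa$. Then for all but $O(\sqrt P)$ primes $p\in[P,2P]$, the expected number of surviving points of $Y(\F_p)$ that have a short relation is $o(1)$ as $P\to\infty$.
\end{enumerate}
\end{prop}

\begin{proof}
(i) Put $M=\lfloor m/2\rfloor$. The Fej\'er kernel
\[
\Phi(\theta)=\sum_{|a|<M}\Big(1-\frac{|a|}M\Big)e^{2\pi ia\theta}
\]
is nonnegative, and it is at least $4M/\pi^2$ when $\|\theta\|\le1/m$. By the orthogonality of characters, the expectation of $\prod_i\Phi(\chi_1(w_i))$ is at most the number of $a\in\Z^\ell\cap[-m,m]^\ell$ with $w^a=1$. This number is at most $(2m+1)^{\ell-\rho}$. So $\|\chi_1(w)\|\le1/m$ has probability at most $Cm^{-\rho}$, and the characters are independent.

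\medskip\noindent
(ii) Apply Lemma~\ref{lem:reduction} with $L=(2P)^{1/(\kappa r)}\ge m$. For $r\ge2c$ it excludes $O(\sqrt P)$ primes. Let $b$ be the numerator of $\kappa$. A point as in (i) with $\rho<\ell$ lies in a subgroup $H$ of dimension $\rho$ defined by $\ell-\rho$ short relations. There are at most $(2L+1)^{\ell^2}$ such subgroups. Since $Y$ is thin, $\dim(Y\cap H)\le\rho/\kappa-1/b$. So the expected number of these points that survive is
\[
O\big(L^{c+\ell^2}\,p^{\rho/\kappa-1/b}\,m^{-\rho r}\big)=O\big(L^{c+\ell^2}p^{-1/b}\big),
\]
where the implied constants may depend on $r$ and $\gamma$. This is $o(1)$ if $r>b(c+\ell^2)$.
\end{proof}

\subsection{A covering lemma}

The union bound shows that sets of total measure less than $1$ cannot cover a probability space. For the sets that concern us, the next lemma allows an arbitrarily large total measure.

\begin{lemma}\label{lem:cover}
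For every positive integer $N$, every $\mu>0$ and every function $f$ there is $\delta_0>0$ with the following property. Let $\Lambda$ be a finitely generated free abelian group, and let $\cP$ be a finite family of tuples $w=(w_1,\dots,w_{\ell(w)})$ of elements of $\Lambda$, with $1\le\ell(w)\le N$. Assume that
\begin{enumerate}[(a)]
\item the entries of any one tuple, and of any two tuples together, are linearly independent;
\item for every $R$, a subspace of $\Lambda\otimes\R$ of dimension at most $R$ contains all entries of at most $f(R)$ tuples;
\item $0<\delta\le\delta_0$ and $\sum_{w\in\cP}(2\delta)^{\ell(w)}\le\mu$.
\end{enumerate}
Then there is a homomorphism $\alpha:\Lambda\to\R/\Z$ with $\|\alpha(w)\|>\delta$ for all $w\in\cP$.
\end{lemma}

\begin{proof}
We take integers $T$ and $R$ such that $T$ is large in terms of $\mu$, and $R$ is large in terms of $T$, $N$ and $\mu$. We then take $\delta_0$ small in terms of all of these and $f(R)$.

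Let $\vol$ be the Haar probability measure on the torus $\Hom(\Lambda,\R/\Z)$, and let $B_w=\{\alpha:\|\alpha(w)\|\le\delta\}$. By (a), the random variables $(\alpha(w_1),\dots,\alpha(w_{\ell(w)}))$, $w\in\cP$, are uniformly distributed and pairwise independent. In particular $p_w:=\vol(B_w)=(2\delta)^{\ell(w)}$. We show that the sets $B_w$ do not cover the torus.

\medskip\noindent
\emph{Ordering the tuples.} Suppose that the entries of a subfamily $\cP'$ span a space $E$ of dimension at least $R$. The form
\[
q(\beta)=\sum_{w\in\cP'}p_w\sum_i\beta(w_i)^2
\]
is positive definite on the dual of $E$. Let $|\cdot|$ be the dual Euclidean norm on $E$. Summing $q$ over a $q$-orthonormal basis gives
\[
\sum_{w\in\cP'}p_w\sum_i|w_i|^2=\dim E\ge R .
\]
So some entry $v$ of some tuple $w\in\cP'$ has $|v|^2\ge R/(N\mu)$. The functional $\beta_w=\langle v,\cdot\rangle/|v|^2$ satisfies $\beta_w(v)=1$ and $q(\beta_w)\le N\mu/R$. Extend it linearly to $\Lambda\otimes\R$.

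Starting from $\cP'=\cP$, we repeatedly choose such a tuple $w$, place it last among the tuples of $\cP'$, and remove it. The process stops when the remaining tuples span a space of dimension less than $R$. These tuples form an \emph{initial segment}, which by (b) has $\sum p_w\le2\delta f(R)\le1/2$. Every later tuple $w$ has a functional $\beta_w$ that equals $1$ on one of its entries and, by the Cauchy--Schwarz inequality, satisfies
\begin{equation}\label{eq:beta}
\sum_{w'\text{ before }w}p_{w'}\sum_i|\beta_w(w'_i)|\le\frac{N\mu}{\sqrt R}.
\end{equation}

\medskip\noindent
\emph{Removing one block.} Cut the tuples after the initial segment into at most $4\mu+1$ consecutive blocks, each with $\sum p_w\le1/2$. This is possible because $p_w\le1/4$. Fix a block, and let $A$ be the complement of the union of the sets $B_{w'}$ over all tuples $w'$ preceding this block.

For $w$ in the block and $1\le j\le T$, let $\tau_{w,j}$ be the element $3j\delta\beta_w\bmod1$ of the torus. As $\beta_w$ equals $1$ on an entry of $w$ and $\delta$ is small, the $T$ sets $B_w+\tau_{w,j}$ are disjoint. For $\tau=\tau_{w,j}$ we have
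\[
(A+\tau)\setminus A\subseteq\bigcup_{w'}\big(B_{w'}\setminus(B_{w'}+\tau)\big),
\]
and
\[
\vol\big(B_{w'}\setminus(B_{w'}+\tau)\big)\le\tfrac32Tp_{w'}\sum_i|\beta_w(w'_i)| .
\]
Each set in this union is independent of $B_w+\tau$. With $\eta=\frac32TN\mu/\sqrt R$, inequality~\eqref{eq:beta} therefore gives
\begin{equation}\label{eq:shift}
\vol(A\cap B_w)=\vol\big((A+\tau)\cap(B_w+\tau)\big)\le\vol\big(A\cap(B_w+\tau)\big)+\eta p_w .
\end{equation}

Let $S(\alpha)$ be the number of tuples $w$ in the block with $\alpha\in\bigcup_j(B_w+\tau_{w,j})$. It is a sum of pairwise independent indicators with mean at most $T/2$, so its variance is at most $T/2$. Hence
\[
\int_AS\le\frac T2\vol(A)+\sqrt T .
\]
Average~\eqref{eq:shift} over $j$ and sum over the block. This shows that the sets $B_w$ of the block cover a part of $A$ of measure at most $\frac12\vol(A)+T^{-1/2}+\eta$. So the part of $A$ that remains uncovered has measure at least $\frac12\vol(A)-T^{-1/2}-\eta$.

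\medskip
After the initial segment the uncovered set has measure at least $1/2$. After all the blocks its measure is therefore at least $2^{-4\mu-2}-2(T^{-1/2}+\eta)$, which is positive by the choice of $T$ and $R$.
\end{proof}

\subsection{Characters and $K_{t,s}$-free graphs}

We now combine the three preceding subsections.

\begin{prop}\label{prop:characters}
Let $Z\subseteq\Gm^N$ be a semistable variety over $\Q$ without torsion points. There is an integer $r$ such that the following holds for every $0<\varepsilon<1$ and every sufficiently large $P$. There are a prime $p\in[P,2P]$, characters $\chi_0,\dots,\chi_r$ of $\F_p^*$, and positive integers $m_0,\dots,m_r$ with
\[
\tfrac12\varepsilon p^{1/\kappa}\le m_0m_1\cdots m_r\le\varepsilon p^{1/\kappa},
\]
such that no $z\in Z(\F_p)$ satisfies $\|\chi_j(z)\|\le2/m_j$ for all $j$.
\end{prop}

\begin{proof}
Apply Proposition~\ref{prop:strat}. For $1\le\ell\le N$ let $\cX_\ell$ be the union of the varieties $X_i$ lying in $\Gm^\ell$ and of their Galois conjugates, which are also stable. The set $\cX_\ell$ is defined over $\Q$ and has dimension at most $\ell/\kappa$. By Proposition~\ref{prop:thin} it is thin, and for one common choice of $h$ and $B$ all the sets
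\[
\{(w,w')\in\cX_\ell\times\cX_{\ell'}:w\not\prec w'\}
\]
are thin as well. Fix $r$ so that Proposition~\ref{prop:random}(ii) applies to these finitely many thin sets.

For large $p$, every point of $Z(\F_p)$ is sent into some $\cX_\ell(\F_p)$ by one of the maps $\pi_i$. Let $B_0$ be an integer such that $\|\chi(\pi_i(z))\|\le B_0\|\chi(z)\|$ always holds. It is enough to find characters and integers, with product in the stated range, such that
\begin{equation}\label{eq:goal}
\text{no point $w$ of any $\cX_\ell(\F_p)$ has $\|\chi_j(w)\|\le1/m_j$ for all $j$.}
\end{equation}
Indeed, we can then apply this with $\varepsilon/(2B_0)^{r+1}$ in place of $\varepsilon$ and multiply every $m_j$ by $2B_0$.

\medskip\noindent
\emph{The characters $\chi_1,\dots,\chi_r$.} Let $m_0$ be a large integer, independent of $P$, to be chosen below. Put $\gamma=\varepsilon/m_0$, and let $m_1=\dots=m_r=m$ be given by~\eqref{eq:m}. Then $m_0m^r=(1-o(1))\varepsilon p^{1/\kappa}$, as required. For large $P$ we can choose $p\in[P,2P]$ outside the exceptional sets of Proposition~\ref{prop:random}(ii). Choose $\chi_1,\dots,\chi_r$ at random, and let $\cP$ be the set of surviving points of $\bigcup_\ell\cX_\ell(\F_p)$.

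Since $|\cX_\ell(\F_p)|=O(p^{\ell/\kappa})$, Proposition~\ref{prop:random} gives
\[
\mathbb E\sum_{w\in\cP}m_0^{-\ell(w)}\le\sum_{\ell=1}^NO(p^{\ell/\kappa})\,C^r(m_0m^r)^{-\ell}+o(1)\le\frac{\mu_0}2
\]
for large $P$. The important point is that $\mu_0$ depends on $Z$, $\kappa$ and $\varepsilon$, but not on $m_0$. By Markov's inequality and Proposition~\ref{prop:random}(ii), we can fix $\chi_1,\dots,\chi_r$ so that
\begin{enumerate}[(1)]
\item $\sum_{w\in\cP}m_0^{-\ell(w)}\le\mu_0$;
\item no $w\in\cP$ has a short relation;
\item if $w,w'\in\cP$ and the joint tuple $(w,w')$ has a short relation, then $w\prec w'$.
\end{enumerate}

Let $\cP'\subseteq\cP$ be a maximal subfamily in which no two distinct members have a joint short relation. By (3), for every $w'\in\cP$ there is $w\in\cP'$ with $w\prec w'$. Put $\delta=NB/m_0$, and write $w^h$ for the coordinatewise power. If $\|\chi_0(w')\|\le1/m_0$, then $\|\chi_0(w^h)\|\le\delta$. So~\eqref{eq:goal} follows once we find a character $\chi_0$ with
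\begin{equation}\label{eq:last}
\|\chi_0(w^h)\|>\delta\qquad\text{for all }w\in\cP'.
\end{equation}

\medskip\noindent
\emph{The character $\chi_0$.} Let $f$ be the sum of the functions given by Lemma~\ref{lem:ess} for the stable varieties that make up the sets $\cX_\ell$, and let $\mu=(2NB)^N\mu_0$. Choose $m_0$ so large that $\delta\le\delta_0(N,\mu,f)$ in Lemma~\ref{lem:cover}. We claim that~\eqref{eq:last} can be satisfied whenever $P$ is large enough.

Suppose that it cannot, for a sequence of primes $p\to\infty$ and corresponding families $\cP'$. By (1) these families have at most $\mu_0m_0^N$ members. After passing to a subsequence, they all have the same number of tuples of each length. List their entries as $g_1^{(p)},\dots,g_J^{(p)}$. In a nonprincipal ultraproduct of the fields $\F_p$, these lists define elements $g_1,\dots,g_J$. They generate a field of characteristic $0$, which we embed in $\C$. In this way we obtain a family of distinct complex points $w$ of the sets $\cX_\ell$. Since $m\to\infty$, the entries of any one or any two of these points are multiplicatively independent.

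Let $\Gamma=\langle g_1,\dots,g_J\rangle$, and let $\Lambda$ be $\Gamma$ modulo torsion. The images of the tuples $w^h$ in $\Lambda$ satisfy condition (a) of Lemma~\ref{lem:cover}. They satisfy (b) by the choice of $f$, and (c) by (1). So there is a homomorphism $\alpha:\Gamma\to\R/\Z$ with $\|\alpha(w^h)\|>\delta$ for all $w$ in the family.

These inequalities define an open set $U\subseteq(\R/\Z)^J$ containing the point $(\alpha(g_1),\dots,\alpha(g_J))$. Thus $U$ meets the closed subgroup $G=\Hom(\Gamma,\R/\Z)$ of $(\R/\Z)^J$, and $U\cap G$ has positive Haar measure in $G$. Let $\nu_p$ be the distribution of $(\chi(g_1^{(p)}),\dots,\chi(g_J^{(p)}))$ for a uniformly random character $\chi$ of $\F_p^*$. Its Fourier coefficient at $a\in\Z^J$ is $1$ if $\prod_i(g_i^{(p)})^{a_i}=1$, and $0$ otherwise. Hence $\nu_p$ converges weakly, along the ultrafilter, to the Haar measure of $G$. It follows that $\nu_p(U)>0$ for some $p$ in the sequence. This gives a character satisfying~\eqref{eq:last}, a contradiction.
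\end{proof}

It remains to turn the characters into a graph.

\begin{proof}[Proof of Theorem~\ref{thm:transfer}]
Fix $0<\varepsilon<1$, let $n$ be large, and define $P$ by $\varepsilon(2P)^{1+1/\kappa}=n$. By Lemma~\ref{lem:torsion}, Proposition~\ref{prop:characters} applies to $Z_{t,s}$. With the data that it provides, put $A=\prod_{j=0}^r\Z/m_j\Z$ and define
\[
c:\F_p^*\to A,\qquad c(u)=\big(\lfloor m_j\chi_j(u)\rfloor\big)_{j=0}^r .
\]
Our graph has vertex set $\F_p\times A$. Two distinct vertices $(x,a)$ and $(y,b)$ are adjacent if
\[
x+y\ne0\qquad\text{and}\qquad c(x+y)=a+b .
\]

Suppose that vertices $(x_i,a_i)$, $1\le i\le t$, and $(y_l,b_l)$, $1\le l\le s$, form a copy of $K_{t,s}$. Two vertices with the same first coordinate have no common neighbour. So $(x_1,\dots,x_t;-y_1,\dots,-y_s)$ is a grid, and it defines a point $z\in Z_{t,s}(\F_p)$ with
\[
z_{il}=\frac{(x_1+y_1)(x_i+y_l)}{(x_1+y_l)(x_i+y_1)} .
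\]
The adjacencies give
\[
c(x_1+y_1)+c(x_i+y_l)=c(x_1+y_l)+c(x_i+y_1).
\]
Therefore $m_j\chi_j(z_{il})$ is congruent modulo $m_j$ to the sum of two fractional parts minus the sum of two others. Hence $\|\chi_j(z)\|<2/m_j$ for all $j$, contrary to Proposition~\ref{prop:characters}. So the graph is $K_{t,s}$-free.

The number $p|A|$ of vertices lies between $n/8$ and $n$. A vertex $(x,a)$ has exactly one neighbour $(y,b)$ for each $y\notin\{x,-x\}$, so all degrees are at least $p-2$. After adding isolated vertices we obtain
\[
\ex(n,K_{t,s})\ge\frac n{16}(P-2)\ge\frac1{40}\,\varepsilon^{-\frac\kappa{\kappa+1}}\,n^{2-\frac1{\kappa+1}}
\]
for all large $n$. As $\varepsilon$ was arbitrary, the theorem follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Theorem~\ref{thm:rank} we may apply Theorem~\ref{thm:transfer} with $t=4$, $s=5$ and $\kappa=2$. Finally, a $K_{4,5}$-free graph is also $K_{4,6}$-free.
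\end{proof}

\section{Concluding remarks}\label{sec:remarks}

If the conjecture of~\cite{MRSz} is true, then by Theorem~\ref{thm:main} the orders of magnitude of $\ex(n,K_{4,5})$ and $\ex(n,K_{4,6})$ lie strictly between those of $\ex(n,K_{3,3})$ and $\ex(n,K_{4,7})$. That conjecture remains open, as do the following questions.

\paragraph{The exponent for $K_{4,6}$.}
The variety $Z_{4,6}$ has dimension $7$ and rank $15$, so one might hope to take $\kappa=15/7$ and obtain a power improvement. This fails because of the grids
\[
(\pm x_1,\pm x_2;\ \pm y_1,\pm y_2,\pm y_3).
\]
They form a family of dimension $4$. The squares of their mixed cross-ratios lie in the group generated by the six functions $(x_i-y_j)/(x_i+y_j)$ and two mixed cross-ratios of $(x_1^2,x_2^2;y_1^2,y_2^2,y_3^2)$. So the rank is at most $8$, and $\kappa=2$ is the limit for $K_{4,6}$ too. We do not know whether $\ex(n,K_{4,6})\ge n^{5/3+c}$ for some $c>0$. Since our proof uses compactness, it also gives no explicit rate in Theorem~\ref{thm:main}.

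\paragraph{The graph $K_{4,4}$.}
Here $Z_{4,4}$ has dimension $5$ and lies in $\Gm^9$, so it is not $2$-semistable. Deciding whether $\ex(n,K_{4,4})/n^{5/3}$ tends to infinity will need a further idea.

\paragraph{Larger complete bipartite graphs.}
For $K_{t,t}$, the exponent in~\eqref{eq:deletion} corresponds to $\kappa=(t-1)/2$. The ratio of rank to dimension for the whole of $Z_{t,t}$ is $(t-1)^2/(2t-3)$, which is larger. For even $t$, two orbits of a dihedral group of order $t$ give a family of dimension $2$ and rank at most $t-1$, so nothing is gained in the exponent. For odd $t$ we know of no such family.

\begin{conjecture}
For every odd $t\ge7$ the variety $Z_{t,t}$ is $\kappa$-semistable for some $\kappa>(t-1)/2$.
\end{conjecture}

By Theorem~\ref{thm:transfer}, each case of this conjecture would improve the probabilistic lower bound on $\ex(n,K_{t,t})$ by a power of $n$. Our evidence is limited to computations with symmetric grids.

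\section{Appendix}

\subsection{Points in groups of bounded rank}

We use the following theorem of Evertse, Schlickewei and Schmidt~\cite{ESS}. Let $\Gamma\subseteq\C^*$ have rank at most $R$, and let $a_1,\dots,a_k\in\C^*$. Then the number of solutions $u\in\Gamma^k$ of $a_1u_1+\dots+a_ku_k=1$ with no vanishing subsum is bounded in terms of $k$ and $R$ only.

\begin{proof}[Proof of Lemma~\ref{lem:ess}]
Fix finitely many polynomials defining the closure $\overline Y$ in $\Gm^\ell$. For $w\in Y\cap\Gamma^\ell$, split the terms of each polynomial, evaluated at $w$, into minimal vanishing subsums. The \emph{type} of $w$ consists of this splitting and the ratios of the terms within each subsum. By the theorem above, the number of types is bounded in terms of $Y$ and $R$.

The points of $\Gm^\ell$ having the same ratios as $w$ form a coset $wH\subseteq\overline Y$, where the algebraic subgroup $H$ depends only on the splitting. If $\dim H>0$, then the component of $wH$ through $w$ meets $Y$ in a variety $W$ with $\rk W=\dim W>0$. This contradicts semistability. So $H$ is finite, and each type accounts for a bounded number of points.
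\end{proof}

\subsection{Reduction modulo $p$}

We use two standard estimates for polynomials $F_1,\dots,F_k$ of degree at most $\Delta\ge3$ in $v$ variables. By B\'ezout's inequality~\cite{He}, the degrees of the components of their zero set add up to at most $\Delta^v$. By Koll\'ar's effective Nullstellensatz~\cite{Ko}, if $G$ vanishes on the zero set, then a power of $G$ can be written as $\sum G_iF_i$ with $\deg(G_iF_i)\le(1+\deg G)\Delta^v$.

\begin{proof}[Proof of Lemma~\ref{lem:reduction}]
All implied constants depend only on $Y$. There are $L^{O(1)}$ systems of equations for $H$, so it suffices to treat one of them. We split $Y$ into locally closed pieces, treat each piece separately, and introduce one extra variable to express its inequations. Then $Y\cap H$ is the zero set in affine $(\ell+1)$-space of $O(1)$ polynomials $F_i$ of degree $O(L)$, with integer coefficients of size $O(1)$. Let $d$ be its dimension, where for the moment $d=-1$ if it is empty.

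For each set $I$ of $d+1$ variables, some nonzero polynomial in these variables of degree $L^{O(1)}$ vanishes on the zero set, by B\'ezout's inequality. By the effective Nullstellensatz, there are therefore polynomials $G_i$ of degree $L^{O(1)}$ such that $Q_I=\sum G_iF_i$ is nonzero and involves only the variables in $I$.

The condition that $\sum G_iF_i$ involve only these variables is a homogeneous linear system in $L^{O(1)}$ unknowns, with integer coefficients of size $O(1)$. By Cramer's rule its solution space has a basis of integer vectors with entries at most $\exp(L^{O(1)})$. One of the basis vectors gives a nonzero $Q_I$. This polynomial remains nonzero modulo all but $L^{O(1)}$ primes.

Suppose that every $Q_I$ is nonzero modulo $p$. Then the zero set of the $F_i$ over $\overline\F_p$ has dimension at most $d$, and it is empty if $d=-1$. Its components have total degree $L^{O(1)}$, so it has at most $L^{O(1)}p^d$ points over $\F_p$.
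\end{proof}

\end{document}
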